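# Universality at the gradient catastrophe without integrability or analyticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dubrovin's universality conjecture for a large class of Hamiltonian perturbations of strictly hyperbolic systems on the line. Near the first point of gradient catastrophe the solution is given, up to $O(\epsilon^{4/7})$, by a special solution of the fourth order Painlevé I equation. Claeys and Grava proved this for the KdV hierarchy with analytic data, by steepest descent. Our argument uses only real variable methods. It applies to smooth data, to catastrophes of any finite order, and to non-integrable equations, among them the generalized KdV equations, defocusing Schrödinger equations with general nonlinearity, and the Fermi–Pasta–Ulam–Tsingou chain.

## 1. Introduction

Solutions of nonlinear hyperbolic equations typically develop an infinite gradient in finite time. When a small dispersive term is added, as in the KdV equation
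$$u_t+uu_x+\tfrac{\epsilon^2}{12}u_{xxx}=0,$$
the singularity is replaced by rapid oscillations. For KdV the limit $\epsilon\to0$ leads to an oscillatory Riemann–Hilbert problem, which Deift, Venakides and Zhou [DVZ] analyzed by steepest descent. That method needs analytic phases, and hence analytic initial data. Deift [De, Problem 3] asked how to do without analyticity. For the long-time asymptotics of AKNS systems, Do [Do] achieved this by real variable methods, with stationary points of arbitrary order. He named the small dispersion limit as a problem where the same would be desirable.

We study this limit at the point $(x_c,t_c)$ where the oscillations are born. Dubrovin [Du1] conjectured that the behavior there depends neither on the data nor on the equation. For a generic solution of a generic Hamiltonian perturbation of a scalar hyperbolic equation, integrable or not, one should have
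$$u=u_c+c_1\epsilon^{2/7}\,U\Big(\frac{x-x_c-\lambda_c(t-t_c)}{c_2\,\epsilon^{6/7}},\frac{t-t_c}{c_3\,\epsilon^{4/7}}\Big)+O(\epsilon^{4/7}),$$
where $U(X,T)$ is a particular real, pole-free solution of
$$X=TU-\Big(\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}\Big).\tag{1.1}$$
The conjecture was extended to two-component systems, including lattices, in [Du2, DGKM]. The function $U$ had appeared earlier in the physics literature on wave breaking [GP, KS].

Claeys and Vanlessen [CV] proved that $U$ exists. Claeys and Grava proved the conjecture for KdV [CG1] and its hierarchy [CG2], for analytic data with a single negative hump. Claeys [C] treated degenerate catastrophes for KdV in the same setting. All these proofs rest on Riemann–Hilbert problems. For non-integrable equations there is numerical evidence [DGK, DGKM], and there are rigorous results before the breaking time [MR] (see also [LWZ]). To our knowledge the conjecture has not been proved for any non-integrable equation, nor for KdV with general smooth data. Its viscous counterpart was established by matched asymptotics [I, ChG, ACG].

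Our goal is to prove the conjecture for the following equations. Let $u$ take values in $\mathbb R^n$. Fix integers $m_1,\dots,m_n\ge0$ and let
$$\mathcal Ju=\big((\epsilon\partial_x)^ju_i\big)_{1\le i\le n,\ 0\le j\le m_i}.$$
The Hamiltonian $\int h(\mathcal Ju)\,dx$ has variational derivative $\mathcal J^*\nabla h(\mathcal Ju)$, and we consider
$$u_t+\mathcal M\,\partial_xB\,\mathcal J^*\nabla h(\mathcal Ju)=0,\qquad u(\cdot,0)=u_{\rm in}.\tag{1.2}$$
Here $B$ is a real symmetric invertible matrix, $\mathcal M=\mathfrak m(-i\epsilon\partial_x)$ is a scalar Fourier multiplier, and $u_{\rm in}$ does not depend on $\epsilon$. Setting $\epsilon=0$ gives
$$u_t+f(u)_x=0,\qquad f(u)=B\nabla_uh(u,0).\tag{1.3}$$
For a constant state $\bar u$, let $\mathsf H(\bar u,\epsilon\xi)$ be the Hermitian symbol of the operator $\mathcal J^*h''(\bar u,0)\mathcal J$. We make the following assumptions.

**(A)** The density $h$ is real and smooth, and $h(\mathcal Ju)$ is even in $\epsilon$. One of the following holds.

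- *PDE case:* $\mathfrak m=1$, and there is an integer $d$ such that $B_{ij}=0$ unless $m_i+m_j=d$.
- *Lattice case:* all $m_i$ are zero, and $\mathfrak m$ is real, even, smooth and bounded, with $\mathfrak m(0)=1$. Here we put $d=0$.

**(B)** The solution $u^0$ of (1.3) with datum $u_{\rm in}$ is smooth on $(\mathbb R\times[0,t_c])\setminus\{(x_c,t_c)\}$. It takes values in a compact set $\Omega$ on which $f'$ has $n$ distinct real eigenvalues. Its derivatives of positive order are bounded in $L^2$ near $x=\pm\infty$, uniformly in $t$.

**(C)** The point $(x_c,t_c)$ is a catastrophe of order $k\ge1$. This means that there are an eigenvalue $\lambda$ of $f'$ and smooth functions $\varphi(a,t)$, $v(a,t)$ near $(0,t_c)$ such that
$$u^0(\varphi(a,t),t)=v(a,t),\qquad\varphi_t=\lambda(v)\qquad(t<t_c),$$
$$\varphi(a,t_c)=x_c-\gamma\frac{a^{2k+1}}{(2k+1)!}+O(a^{2k+2}),\qquad\gamma>0,\qquad\varphi_{at}(0,t_c)=1.$$
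We put $u_c=v(0,t_c)$, $\lambda_c=\lambda(u_c)$ and $r=v_a(0,t_c)$.

**(D)** There are a sign, a constant $c_0>0$ and a velocity $c$ (with $c=0$ in the lattice case) such that
$$\pm\big(\mathsf H(\bar u,\xi)-cB^{-1}\big)\ge c_0\operatorname{diag}\big((1+\xi^2)^{m_i}\big),\qquad\bar u\in\Omega,\ \xi\in\mathbb R.$$

**(E)** The eigenvalue $\lambda_c-\kappa\xi^2+O(\xi^4)$ of $\mathfrak m(\xi)B\,\mathsf H(u_c,\xi)$ has $\kappa\ne0$.

In (C) the variable $a$ labels the characteristics that cross, and $k=1$ is the generic case. The eigenvalue in (E) is the phase velocity of linear waves on the state $u_c$. The density $h$ need only be defined near $\Omega\times\{0\}$.

Next we describe the universal profile. Put $q=2k$ and
$$\rho_0(x,t)=|x|^{1/(q+1)}+|t|^{1/q},\qquad\mathcal C=\{(x,t)\ne0:\ t\le\theta_0|x|^{q/(q+1)}\}.$$
If $\theta_0>0$ is small, the equation $x=tU_0-U_0^{q+1}/(q+1)!$ has a unique real root $U_0(x,t)$ on $\mathcal C$, and $U_0^q/q!-t>0$ there. Define the Lenard polynomials by $\mathcal L_0=1$ and
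$$(2j+1)\,\partial_X\mathcal L_{j+1}[U]=\big(\tfrac14\partial_X^3+2U\partial_X+U_X\big)\mathcal L_j[U],\qquad\mathcal L_{j+1}[0]=0.$$

**Proposition 1.1.** *There is a unique real solution $U\in C^\infty(\mathbb R^2)$ of $U_T+UU_X+\frac1{12}U_{XXX}=0$ with the following property. For every $M$ there is $R$ such that, for all $i,j\ge0$,*
$$|\partial_X^i\partial_T^j(U-U_0)|\lesssim\rho_0^{-(2q+2)-(q+1)i-qj}\qquad(T\le M,\ \rho_0(X,T)\ge R).\tag{1.4}$$
*It solves the equation $X=TU-\mathcal L_{q+1}[U]$ of the Painlevé I hierarchy, which is (1.1) when $k=1$.*

Taking the real root, set
$$\delta=\Big(\frac{12\kappa\epsilon^2}{\gamma^2}\Big)^{\frac1{4k+3}},\qquad X=\frac{x-x_c-\lambda_c(t-t_c)}{\gamma\delta^{2k+1}},\qquad T=\frac{t-t_c}{\gamma\delta^{2k}}.$$

**Theorem 1.2.** *Assume (A)–(E). Let $M>0$ and let $s$ be a sufficiently large integer. For all small $\epsilon$, problem (1.2) has a unique solution*
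$$u^\epsilon\in u_{\rm in}+C\big([0,t_c+M\gamma\delta^{2k}];H^s\big).$$
*Furthermore:*

*(i) Uniformly for $|X|,|T|\le M$,*
$$u^\epsilon(x,t)=u_c+\delta\,U(X,T)\,r+O(\delta^2).\tag{1.5}$$
*The first $s$ derivatives in $X$ of the error are also $O(\delta^2)$.*

*(ii) Uniformly for $x\in\mathbb R$ and $0\le t<t_c$,*
$$u^\epsilon(x,t)=u^0(x,t)+\delta\,(U-U_0)(X,T)\,r+O(\delta^2).\tag{1.6}$$

*Notes:* 1. For $k=1$, (1.5) is Dubrovin's formula, with the conjectured error $O(\epsilon^{4/7})$. Applying it to KdV with the data of [CG1] shows that our $U$ is the function used there. By (1.6), the uniform rate of convergence to $u^0$ up to the breaking time is exactly $\epsilon^{2/(4k+3)}$.

2. *Scalar equations.* Let $n=1$ and $B=\mathfrak m=1$. Condition (D) holds, with $|c|$ large, whenever the coefficient of $\xi^{2m_1}$ in $\mathsf H$ does not vanish on the interval $\Omega$. This covers $u_t+f(u)_x+\epsilon^2u_{xxx}=0$ for every smooth $f$, and the Kawahara equation. It also covers the quasilinear family of [Du1],
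$$h=h_0(u)-\tfrac{\epsilon^2}{24}h_1(u)u_x^2+\epsilon^4\big(h_2(u)u_{xx}^2+h_3(u)u_x^4\big),\qquad\kappa=\tfrac1{12}h_1(u_c),$$
if $h_2\neq0$ on $\Omega$, or if $h_2\equiv0$ and $h_1\ne0$ on $\Omega$.

Let $u_{\rm in}$ be bounded with $u_{\rm in}'\in H^\infty$, and put $g=f'\circ u_{\rm in}$. The characteristics are $x=y+tg(y)$. So (B) and (C) hold if $g'$ attains a negative minimum at exactly one point $y_c$, and $g'-g'(y_c)$ vanishes there to order exactly $2k$. In that case
$$t_c=-1/g'(y_c),\qquad a=(y_c-y)/t_c,\qquad\gamma=t_c^{2k+2}g^{(2k+1)}(y_c),\qquad r=1/f''(u_c).$$

3. *The Fermi–Pasta–Ulam–Tsingou chain* is $\ddot y_j=\Psi'(y_{j+1}-y_j)-\Psi'(y_j-y_{j-1})$. It is obtained from the lattice case with
$$h=\Psi(u_1)+\tfrac12u_2^2,\qquad B=-\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\mathfrak m(\xi)=\frac{\sin(\xi/2)}{\xi/2}.$$
At time $t/\epsilon$ one sets $y_{j+1}-y_j=u_1(\epsilon j+\epsilon/2,t)$ and $\dot y_j=u_2(\epsilon j,t)$. Condition (D) says that $\Psi''>0$ on the range of the solution, and $\kappa=\lambda_c/24\ne0$. The amplitude need not be small.

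4. *Schrödinger equations.* For $i\epsilon\psi_t+\frac{\epsilon^2}2\psi_{xx}=\Psi'(|\psi|^2)\psi$, take $u_1=|\psi|^2$ and $u_2=\epsilon\partial_x\arg\psi$. This is the PDE case with
$$h=\Psi(u_1)+\tfrac12u_1u_2^2+\frac{(\epsilon\partial_xu_1)^2}{8u_1},\qquad B=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad d=1.$$
Condition (D) says that $u_1>0$ and $(u_2-c)^2<u_1\Psi''(u_1)$ on $\Omega$, so the flow is subsonic in some frame. Condition (E) is then automatic.

5. For $n=2$, the hodograph description of a generic catastrophe in [Du2, DGKM] gives (C) with $k=1$, with $a$ an affine function of the Riemann invariant that breaks. For any $n$, simple waves give examples as in Note 2.

6. We do not treat equations whose top order dispersion degenerates. Nor do we treat the elliptic version of the conjecture, for which see [BT, DGKM].

### 1.1. Notational conventions

Implicit constants in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of $\epsilon,x,t$. They may depend on $M$, on the equation and the datum, and on the number of derivatives taken. The $L^2(\mathbb R)$ inner product is $\langle\cdot,\cdot\rangle$, and $\langle T\rangle=1+|T|$. All jets that occur stay near $\Omega\times\{0\}$, so we modify $h$ elsewhere to make its derivatives bounded.

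## 2. Outline of the proof of Theorem 1.2

At a time $\tau$ before the catastrophe, the front has height $\alpha=\tau^{1/q}$, width $\ell=\alpha\tau$ and slope $1/\tau$. The ratio of dispersion to nonlinearity is about $\mu=(|\delta|/\alpha)^{2q+3}$. Since the slope is $1/\tau$, errors can grow like a power of $1/\tau$. We combine two estimates for this growth.

The first, in Section 3, concerns only the linearization of (1.3), and gives an explicit small exponent. It uses John's decomposition into characteristic families [J], with weights on the transversal families in the manner of Goodman [Go].

In Section 4 we insert $U$ into the characteristic label $a$ and obtain an approximate solution with relative error $\alpha\mu$. The first estimate lets us improve this to $\alpha\mu^N$ for any $N$. Nothing is gained in the critical window, where $\mu\sim1$. But the error now decays like an arbitrarily high power as one moves back in time.

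The second estimate, in Section 5, concerns the full equation and uses the Hessian of the Hamiltonian as energy. Its exponent may be large, but it does not depend on $N$. So for large $N$ only the errors made near the critical window matter, and these are $O(\delta^2)$. The use of a high order approximation to offset a weak stability estimate goes back to Strang [St].

Proposition 1.1 is proved independently in Section 6.

## 3. The dispersionless problem

### 3.1. Normalizations and function classes

The reflection $x\mapsto-x$ reverses the signs of $B,\lambda,a,r,\kappa,\delta$ and leaves the theorem unchanged. Dividing $x,t,\epsilon$ by $\gamma$ also leaves it unchanged. So we assume $\delta>0$ and $\gamma=1$. Note that $\epsilon^2\sim\delta^{2q+3}$.

We take $x-x_c-\lambda_c(t-t_c)$ and $t-t_c$ as the new $x$ and $t$. Time then ranges over $I=[-t_c,M\delta^q]$. With $A=f'-\lambda_c$, equation (1.2) becomes $\mathcal P(u)=0$, where
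$$\mathcal P(u)=u_t+A(u)u_x+\mathcal D(u),\qquad\mathcal D(u)=\mathcal M\partial_xB\mathcal J^*\nabla h(\mathcal Ju)-\partial_xf(u).$$
Give $a$ weight $1$ and $t$ weight $q$. By (C),
$$\varphi(a,t)=ta-\frac{a^{q+1}}{(q+1)!}+\text{terms of weight at least }q+2.\tag{3.1}$$
Differentiating $u^0(\varphi,t)=v$ gives
$$\varphi_av_t+(A(v)-\varphi_t)v_a=0\qquad(t\le0).\tag{3.2}$$
In particular $A(u_c)r=0$. Also $r\neq0$, since $\nabla\lambda(u_c)\cdot r=\varphi_{at}(0,0)=1$.

On $I$ define
$$\tau=(M+1)\delta^q-t,\qquad\alpha=\tau^{1/q},\qquad\ell=\alpha\tau,\qquad\mu=(\delta/\alpha)^{2q+3}.$$
Then
$$\delta\le\alpha\lesssim1,\qquad(\epsilon/\ell)^2\sim\alpha\mu\le\delta,\qquad\alpha^2\mu\le\delta^2.\tag{3.3}$$

Let $\mathcal O$ be a small fixed neighborhood of the origin, and let $\rho=\rho_0+\delta$. We say that $g\in S^\nu$ on a subset of $\mathcal O\cap\{t\in I\}$ if there
$$|\partial_x^i\partial_t^jg|\lesssim\rho^{\nu-(q+1)i-qj}\qquad\text{for all }i,j.$$
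Orders add under multiplication, and $\epsilon^2S^\nu\subset S^{\nu+2q+3}$. If $a\in S^1$ and $G$ is smooth with all Taylor terms at the origin of weight at least $\nu$, then $G(a,t)\in S^\nu$.

For functions on $\mathbb R\times I$ and a weight $\omega(t)$, we write $g=O_\infty(\omega)$, respectively $g=O_2(\omega)$, if for all $i,j$
$$\ell^{i+j}\|\partial_x^i\partial_t^jg(t)\|_\infty\lesssim\omega(t),\qquad\text{respectively}\qquad\ell^{i+j-1/2}\|\partial_x^i\partial_t^jg(t)\|_2\lesssim\omega(t).$$
These classes do not depend on the choice of uniformly moving frame. We have $O_2(\omega)\subset O_\infty(\omega)$ by Sobolev's inequality, and $O_\infty(\omega)O_2(\omega')\subset O_2(\omega\omega')$. Bounded Fourier multipliers preserve $O_2(\omega)$.

Suppose that $g\in S^\nu$ near the origin, and that $g$ and its derivatives are bounded in $L^2$ elsewhere. Since $\rho\sim|x|^{1/(q+1)}+\alpha$, integration in $x$ gives
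$$g=O_2(\alpha^\nu)\qquad\text{if }\nu<-(q+1)/2.\tag{3.4}$$

### 3.2. Behavior of $u^0$ near the catastrophe

**Lemma 3.1.** *On $\mathcal C\cap\mathcal O$ the equation $x=\varphi(a_0,t)$ has a smooth solution $a_0(x,t)$ with*
$$|\partial_x^i\partial_t^j(a_0-U_0)|\lesssim\rho_0^{2-(q+1)i-qj}.$$
*For $t\le0$ we have $u^0=v(a_0,t)$, and $u^0-u_c-U_0r$ obeys the same bounds. In particular $\partial_xu^0$ and $\partial_tu^0$ are $O_\infty(1/\tau)$ for $t\le-\delta^q$.*

*Proof.* By (3.1), the function $\eta^{-q-1}\varphi(\eta a,\eta^qt)$ is smooth in $(a,t,\eta)$ and equals $ta-a^{q+1}/(q+1)!$ at $\eta=0$. On the compact set $\mathcal C\cap\{1/2\le\rho_0\le2\}$ the root $U_0$ is simple. The implicit function theorem gives a locally unique root, equal to $U_0+O(\eta)$ in every $C^j$ norm. Scaling back gives the bounds on $a_0$. The other claims follow from (B), (C) and Taylor's formula for $v$. ∎

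### 3.3. The linearized equation

**Lemma 3.2.** *Let $\beta\ge2$, and let $g=O_2(\tau^{-\beta-1})$ for $-t_c\le t\le-\delta^q$. Then the solution of*
$$w_t+\partial_x\big(A(u^0)w\big)=g,\qquad w(\cdot,-t_c)=0,$$
*is $O_2(\tau^{-\beta})$ on this interval.*

*Proof.* Here $\tau\sim|t|$. Let $\lambda_1=\lambda(u^0)-\lambda_c,\lambda_2,\dots,\lambda_n$ be the eigenvalues of $A=A(u^0)$. Choose smooth unit right eigenvectors $r_i$ and dual left eigenvectors $l_i$. Put $\sigma=\max(0,-\partial_x\lambda_1)$. We claim that
$$\sigma\le|t|^{-1}+C,\qquad\partial_x\lambda_1=-\sigma+O(1),\qquad|u^0_x|\lesssim1+\sigma,\qquad|(\partial_t+\lambda_1\partial_x)u^0|\lesssim1.\tag{3.5}$$
Away from the origin all derivatives of $u^0$ are bounded. Near the origin,
$$\partial_x\lambda_1=\varphi_{at}/\varphi_a,\qquad u_x^0=v_a/\varphi_a,\qquad(\partial_t+\lambda_1\partial_x)u^0=v_t.$$
There $\varphi_{at}$ is close to $1$ and $\varphi_a(a,0)\le0$. Hence $-\varphi_a(a,t)\ge|t|\,\varphi_{at}(a,t)(1-C|t|)$, and (3.5) follows.

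We prove by induction on $j$ that
$$\|\partial_x^jw\|_2\lesssim|t|^{-\beta_j},\qquad\beta_j=\beta+(j-\tfrac12)(1+\tfrac1q).$$
Note that $\beta_j\ge j+\frac54$. The function $z=\partial_x^jw$ solves
$$z_t+Az_x+(j+1)A_xz=g_j:=\partial_x^jg-\sum_{i=2}^{j+1}\binom{j+1}i\partial_x^iA\;\partial_x^{j+1-i}w.$$
By Lemma 3.1 and the induction hypothesis, $\|g_j\|_2\lesssim|t|^{-\beta_j-1}$. The components $z_i=l_iz$ satisfy
$$(\partial_t+\lambda_i\partial_x)z_i+\sum_{i'}\Gamma_{ii'}z_{i'}=l_ig_j,\qquad\Gamma_{ii'}=(j+1)l_iA_xr_{i'}-\big((\partial_t+\lambda_i\partial_x)l_i\big)r_{i'}.$$
By (3.5), every $\Gamma_{ii'}$ is $O(1+\sigma)$. Since $l_1A_xr_1=\partial_x\lambda_1$, we also have $\Gamma_{11}=-(j+1)\sigma+O(1)$.

For a large constant $L$ and $i\ge2$, let $\omega_i=\exp\big(L\lambda_1\operatorname{sgn}(\lambda_i-\lambda_1)\big)$. Strict hyperbolicity and (3.5) give
$$(\partial_t+\lambda_i\partial_x)\omega_i\le-c'L\sigma\omega_i+C_L,$$
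with $c'>0$ independent of $L$. Put $z'=(z_2,\dots,z_n)$ and
$$E=\int\Big(z_1^2+\sum_{i\ge2}\omega_iz_i^2\Big)dx.$$
Differentiate $E$ and integrate the transport terms by parts. Where $L|\lambda_1|\le1$, the weights lie in $[e^{-1},e]$. There the integrand, apart from the terms with $g_j$, is at most
$$(2j+1)\sigma z_1^2+C\sigma\big(|z_1||z'|+|z'|^2\big)-e^{-1}c'L\sigma|z'|^2+C_L|z|^2.$$
Since $C$ does not depend on $L$, we can fix $L$ so that this is at most $(2j+2)\sigma z_1^2+C_L|z|^2$. The set where $L|\lambda_1|>1$ stays away from the origin, so the integrand is $O(|z|^2)$ on it. Therefore
$$E'\le\Big(\frac{2j+2}{|t|}+C\Big)E+C\|g_j\|_2E^{1/2}.$$
Since $\beta_j>j+1$, Gronwall's inequality gives
$$E(t)^{1/2}\lesssim\int_{-t_c}^t\Big(\frac{|t'|}{|t|}\Big)^{j+1}|t'|^{-\beta_j-1}dt'\lesssim|t|^{-\beta_j}.$$
This completes the induction. The bounds on time derivatives follow from the equation. ∎

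## 4. Reduction to the model case (I): Approximate solutions

We first record the structure of $\mathcal D$. Write $p_j=(\epsilon\partial_x)^ju$. In the PDE case, Taylor's formula and evenness in $\epsilon$ give
$$\mathcal D(u)=\partial_x\Phi,\qquad\Phi=\sum_{j\ge1}K_j(u)p_{2j}+\sum_{i,j\ge1}\Phi_{ij}(u,p_1,p_2,\dots)[p_i,p_j].\tag{4.1}$$
The sums are finite, the $K_j$ are smooth matrices, and the $\Phi_{ij}$ are smooth families of bilinear maps. In the lattice case,
$$\mathcal D(u)=-\tfrac12\mathfrak m''(0)\,\epsilon^2\partial_x^3f(u)+\epsilon^4\mathcal M_4\partial_x^5f(u),\tag{4.2}$$
where $\mathcal M_4$ is a uniformly bounded multiplier. The first term in (4.2) has the form (4.1).

In both cases let $K=K_1(u_c)$. The matrix in (E) equals $f'(u_c)-K\xi^2+O(\xi^4)$. Hence $\kappa=lKr$, where $lA(u_c)=0$ and $lr=1$. So there is a vector $r_*$ with
$$A(u_c)r_*+Kr=\kappa r.\tag{4.3}$$

### 4.1. The first approximation

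**Proposition 4.1.** *There is a smooth function $u^{[1]}$ on $\mathbb R\times I$, equal to $u^0$ at $t=-t_c$, such that:*

*(i) $\partial_xu^{[1]}$ and $\partial_tu^{[1]}$ are $O_2(1/\tau)$, and $\operatorname{dist}(u^{[1]},\Omega)\lesssim\delta$;*

*(ii) $u^{[1]}-u^0=O_2(\alpha\mu)$ for $t\le-\delta^q$;*

*(iii) both asymptotic statements of Theorem 1.2 hold for $u^{[1]}$;*

*(iv) $\mathcal P(u^{[1]})=O_2(\alpha^2\mu/\tau)$.*

*Proof.* Let $W(x,t)=\delta\,U(x/\delta^{q+1},t/\delta^q)$. By the choice of $\delta$,
$$W_t+WW_x+\kappa\epsilon^2W_{xxx}=0.\tag{4.4}$$
Fix $R$ so large that (1.4) holds and $\{t\in I,\ \rho_0\ge R\delta\}\subset\mathcal C$. Then $W\in S^1$, and
$$V:=W-U_0\in\epsilon^2S^{-2q-2}\qquad\text{on }\{\rho_0\ge R\delta\}.$$
Call $\{\rho_0\le2R\delta\}$ the *core*, and call its complement in $\mathcal O$ the *exterior*. In the core $\rho\sim\delta$, so there $S^\nu=\epsilon^2S^{\nu-2q-3}$.

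Let $\chi$ be a smooth function of $(X,T)$ that vanishes for $\rho_0(x,t)\le R\delta$ and equals $1$ in the exterior. Define
$$e=\chi\,(a_0-U_0),\qquad a=W+e,\qquad\tilde u=v(a,t)+\epsilon^2W_{xx}\,r_*.$$
By Lemma 3.1, $e\in S^2$. Also $\epsilon^2W_{xx}\in\epsilon^2S^{-2q-1}\subset S^2$, and $a=a_0+V$ in the exterior. Consequently
$$\tilde u-u_c-Wr\in S^2,\tag{4.5}$$
$$\tilde u-v(a_0,t)-Vr\in\epsilon^2S^{-2q-1}\quad\text{in the exterior}.\tag{4.6}$$

We now compute the residual of $\tilde u$. We write $\equiv$ for equality modulo $\epsilon^2S^{-3q-1}$.

*The hyperbolic part.* The left side of (3.2) is smooth and vanishes for $t\le0$. So for $t\in I$ it is smaller than any power of $\delta$, together with its derivatives. Put $\Sigma=x-\varphi(a,t)$. The chain rule and (3.2) give
$$\big(\partial_t+A(v(a,t))\partial_x\big)\big[v(a,t)\big]\equiv v_t\,\Sigma_x+v_a\big(a_t+\varphi_t(a,t)a_x\big).\tag{4.7}$$

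In the core, $\Sigma\in S^{q+1}$ by (3.1). In the exterior, $\Sigma=\varphi(a_0,t)-\varphi(a_0+V,t)\in S^q\cdot V$. In both regions $\Sigma_x\in\epsilon^2S^{-2q-3}$. Since $q\ge2$, we get $\Sigma_x\equiv0$.

Next let $G(a,t)=\int_0^a(\varphi_t(a',t)-a')\,da'$. By (3.1), its Taylor terms have weight at least $3$. We have
$$a_t+\varphi_t(a,t)a_x=W_t+WW_x+\Theta[W],$$
$$\Theta[W]=e_t+\partial_x\big(We+\tfrac12e^2+G(W+e,t)\big).$$
In the core, $\Theta[W]\in S^{2-q}=\epsilon^2S^{-3q-1}$. In the exterior $\Theta[U_0]=0$, because the equations defining $a_0$ and $U_0$ imply
$$\partial_ta_0+\varphi_t(a_0,t)\partial_xa_0=0,\qquad\partial_tU_0+U_0\partial_xU_0=0.$$
So in the exterior
$$\Theta[W]=\partial_x\big(eV+G(a_0+V,t)-G(a_0,t)\big)\in\partial_x(S^2\cdot V)\subset\epsilon^2S^{-3q-1}.$$
Finally, $v_a-r\in S^1$ and $W_{xxx}\in S^{-3q-2}$. By (4.4), the right side of (4.7) is therefore $\equiv-\kappa\epsilon^2W_{xxx}\,r$.

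*The corrector.* The term $\epsilon^2W_{xx}r_*$ lies in $\epsilon^2S^{-2q-1}$, so its time derivative is $\equiv0$. It changes the flux $f(u)-\lambda_cu$ by $\epsilon^2W_{xx}A(u_c)r_*$, modulo $\epsilon^2S^{-2q}$. Its contribution to the residual is thus $\equiv\epsilon^2W_{xxx}A(u_c)r_*$.

*The dispersive part.* For $u=\tilde u$ we have $p_j\in\epsilon^jS^{1-j(q+1)}$. Hence $p_j\in\epsilon S^{-q}$ for all $j\ge1$, and $p_{2j}\in\epsilon^2S^{-2q}$ for $j\ge2$. With (4.5) this gives $\Phi-\epsilon^2W_{xx}Kr\in\epsilon^2S^{-2q}$. So $\partial_x\Phi\equiv\epsilon^2W_{xxx}Kr$.

The three contributions cancel by (4.3):
$$\tilde u_t+A(\tilde u)\tilde u_x+\partial_x\Phi\in\epsilon^2S^{-3q-1}.\tag{4.8}$$

*Gluing.* Let $\zeta\in C_c^\infty(\mathcal O)$ equal $1$ near the origin. Away from the origin, extend $u^0$ smoothly to small $t>0$, keeping the bounds in (B). We can arrange that the extension equals $v(a_0,t)$ on $\operatorname{supp}\zeta$. It solves the hyperbolic system on $I$ up to an error smaller than any power of $\delta$. Set
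$$u^{[1]}=\zeta\tilde u+(1-\zeta)u^0.$$
Where $\zeta\ne1$, (4.6) shows that $u^{[1]}-u^0$ is $O(\epsilon^2)$ in $L^2$ with all derivatives. The same then holds for the left side of (4.8) evaluated at $u^{[1]}$.

The derivative bounds in (i) follow from (4.5) and (3.4). By (4.6) in the exterior, and by (4.5) and Lemma 3.1 in the core, we have $\tilde u-u^0\in\epsilon^2S^{-2q-2}$ for $t\le-\delta^q$. This gives (ii). Since $\partial_t\tilde u\in S^{1-q}$, the function $u^{[1]}$ changes by $O(\delta)$ after time $-\delta^q$. Together with (ii), this gives the distance bound in (i).

Formula (1.5) and its derivatives follow from (4.5). Formula (1.6) follows from (4.5) and Lemma 3.1 in the core, and from (4.6) in the exterior. Where $\zeta\ne1$ it holds because $V=O(\epsilon^2)$.

Since $\epsilon^2\alpha^{-3q-1}\sim\alpha^2\mu/\tau$, (iv) follows from (4.8) and (3.4). In the lattice case we must add the last term of (4.2). By (i) and (3.3), it is $O_2(\epsilon^4\ell^{-4}/\tau)=O_2(\alpha^2\mu^2/\tau)$. ∎

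### 4.2. Improvement before the critical window

**Proposition 4.2.** *For every $N\ge1$ there is $u^{[N]}$, equal to $u^0$ at $t=-t_c$, with*
$$u^{[N]}-u^{[1]}=O_2(\alpha^2\mu),\qquad\mathcal P(u^{[N]})=O_2(\alpha^2\mu^N/\tau).$$

*Proof.* Suppose that $u=u^{[N]}$ has been constructed. We have
$$\alpha^2\mu^N=\delta^{N(2q+3)}\tau^{-\beta},\qquad\beta=\frac{N(2q+3)-2}{q}>2.\tag{4.9}$$
Lemma 3.2 with $g=-\mathcal P(u)$ gives a solution $\tilde w=O_2(\alpha^2\mu^N)$ for $t\le-\delta^q$. Let $\chi_0$ be a smooth function of $t/\delta^q$, equal to $1$ for $t\le-3\delta^q$ and to $0$ for $t\ge-2\delta^q$. Put $w=\chi_0\tilde w$ and $u^{[N+1]}=u+w$. Then
$$\begin{aligned}\mathcal P(u+w)={}&(1-\chi_0)\mathcal P(u)+(\partial_t\chi_0)\tilde w\\&+\partial_x\big[f(u+w)-f(u)-f'(u^0)w\big]+\big[\mathcal D(u+w)-\mathcal D(u)\big].\end{aligned}$$
The first two terms are $O_2(\alpha^2\mu^N/\tau)$ and are supported where $\mu\sim1$.

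By Proposition 4.1(ii), the first bracket is $O_\infty(\alpha\mu)\,w$. Every term of (4.1) and (4.2) contains at least two factors $\epsilon\partial_x$ besides the outer derivative. So the second bracket is $O_2\big(\ell^{-1}(\epsilon/\ell)^2\alpha^2\mu^N\big)$.

By (3.3) and $\alpha/\ell=1/\tau$, all four terms are $O_2(\alpha^2\mu^{N+1}/\tau)$. ∎

## 5. Reduction to the model case (II): Stability

**Proposition 5.1.** *For each large integer $s$ there is $N$ such that, for small $\epsilon$, problem (1.2) has a solution $u^\epsilon$ on $I$ with*
$$\sum_{i\le s}\ell^{i-1/2}\big\|\partial_x^i(u^\epsilon-u^{[N]})\big\|_2\lesssim\alpha^2\mu^N.$$

We pass to the frame that moves with the velocity $c$ of (D). Replace $h$ by $\pm(h-\frac c2u\cdot B^{-1}u)$ and $B$ by $\pm B$. The equation then has the form (1.2), and (D) holds with $c=0$ and the plus sign.

Put $p=\mathcal Ju^{[N]}$. By Propositions 4.1 and 4.2,
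$$\ell^{i+j}\|\partial_x^i\partial_t^jp\|_\infty\le(C+C_N\delta)\,\alpha\qquad(i+j\ge1),\tag{5.1}$$
where $C$ does not depend on $N$. We use only finitely many of these bounds, the number depending on $s$. We take $\epsilon$ so small that $C_N\delta\le1$ in all of them. **In the estimates that follow, constants are independent of $N$ unless they are written $C_N$.**

### 5.1. Norms and elliptic estimates

Let $\Lambda=(1+\ell\partial_x)(1+\epsilon\partial_x)^d$ and $|g|_i=\ell^{-1/2}\|\Lambda^ig\|_2$. In the variable $x/\ell$ this norm is equivalent to
$$\|g\|_{H^i}+(\epsilon/\ell)^{id}\|g\|_{H^{i+id}}.$$
Let $G$ be smooth with bounded derivatives. By (5.1), multiplication by $G(p)$ is bounded in these norms. For $i\ge1$ and $|z|_i\le1$, the Sobolev and Moser inequalities, applied to each summand, give
$$\|g\|_\infty\lesssim|g|_1,\qquad|gg'|_i\lesssim|g|_i|g'|_i,\qquad|G(p+z)-G(p)|_i\lesssim|z|_i.\tag{5.2}$$

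By Leibniz's rule and $\epsilon\le\ell$, we have $|[\Lambda^i,G(p)]g|_0\lesssim|(1+\ell\partial_x)^{-1}g|_i$. Splitting into high and low frequencies, we obtain for every $\theta>0$
$$|g|_{i-1}+\big|[\Lambda^i,G(p)]g\big|_0\le\theta|g|_i+C_\theta|g|_0.\tag{5.3}$$
By (A), $\mathcal JB\mathcal J^*$ is a polynomial of degree at most $d$ in $\epsilon\partial_x$. Hence
$$|\ell\partial_x\mathcal JB\mathcal J^*g|_i\lesssim|g|_{i+1}.\tag{5.4}$$

We also have Gårding's inequality
$$\langle h''(p)\mathcal Jg,\mathcal Jg\rangle\gtrsim\|\mathcal Jg\|_2^2.\tag{5.5}$$
To see this, take a partition of unity $\sum\eta_j^2=1$ subordinate to intervals of length $L\epsilon$. Commuting the $\eta_j$ with $\mathcal J$ costs $O(L^{-1})\|\mathcal Jg\|_2^2$. Fix $L$ large. On each interval $p$ is within $o(1)$ of a point of $\Omega\times\{0\}$, by Proposition 4.1(i), (5.1) and (3.3). For such a constant state, (5.5) follows from (D) and Plancherel's theorem.

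Let $\Pi$ be the orthogonal projection onto a bounded symmetric interval of frequencies. All constants below are independent of $\Pi$.

**Lemma 5.2.** *If $g=\Pi g$ and $i\ge0$, then*
$$|\mathcal Jg|_{i+1}\lesssim\big|\ell\partial_x\Pi\mathcal JB\mathcal J^*h''(p)\mathcal Jg\big|_i+|\mathcal Jg|_0.$$

*Proof.* Let $F=\Pi\mathcal J^*h''(p)\mathcal Jg$. Apply (5.5) to $\Lambda^{i+1}g$, and commute $\Lambda^{i+1}$ with $h''(p)$ using (5.3). This gives
$$|\mathcal Jg|_{i+1}^2\lesssim\ell^{-1}\big|\langle\Lambda^{i+1}F,\Lambda^{i+1}g\rangle\big|+|\mathcal Jg|_0^2.$$
By Cauchy–Schwarz in each component,
$$|\mathcal Jg|_{i+1}\lesssim\sum_j\big|(1+\epsilon\partial_x)^{-m_j}F_j\big|_{i+1}+|\mathcal Jg|_0.$$
The matrix $B^{-1}$ has the same block structure as $B$. So $F_j$ is a linear combination of those $(BF)_{j'}$ for which $m_{j'}=d-m_j$. The sum is therefore $\lesssim|(1+\ell\partial_x)\mathcal JBF|_i$. Frequencies with $\ell|\xi|\ge1$ contribute at most $C|\ell\partial_x\mathcal JBF|_i$. The others contribute at most $C|\mathcal Jg|_0$. ∎

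### 5.2. Proof of Proposition 5.1

We look for $u^\epsilon=u^{[N]}+w$, and write $z=\mathcal Jw$. First we solve the ordinary differential equation in $\Pi L^2$
$$w_t+\Pi\mathcal M\partial_xB\mathcal J^*\big[\nabla h(p+z)-\nabla h(p)\big]=-\Pi\mathcal P(u^{[N]}),\qquad w(-t_c)=0.\tag{5.6}$$
Let $D=\partial_t$ in the PDE case and $D=\partial_x$ in the lattice case. Put
$$\mathcal N=\sum_{j=0}^s\ell^j|D^jz|_{s-j},\qquad\mathcal N_0=\sum_{j=0}^s\ell^j|D^jz|_0.$$
At $t=-t_c$ the residual and all its derivatives are $O(\epsilon^{2N})$ in $L^2$. By (5.6) and induction, so are all derivatives of $w$. Thus $\mathcal N\le C_N\alpha^2\mu^N$ initially. We work on the maximal interval on which
$$\mathcal N\le\delta.\tag{5.7}$$

*Step 1: Differentiating the equation.* Write
$$D^j\big[\nabla h(p+z)-\nabla h(p)\big]=G_jD^jz+Q_j.$$
Here $G_0=\int_0^1h''(p+\theta z)\,d\theta$ and $Q_0=0$, while $G_j=h''(p+z)$ for $j\ge1$. By the chain rule, $Q_j$ is a sum of terms of two kinds, in which $G$ denotes a derivative of $h$:

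- $G(p+z)-G(p)$ times a nonempty product of derivatives of $p$;
- $G(p+z)$ times a product of at least two derivatives of $p$ or $z$, at least one of them a derivative of $z$.

In each product the orders are positive and add up to $j$. In particular, $z$ is differentiated at most $j-1$ times. From (5.1), (5.2) and $\mathcal N\le\delta\le\alpha$ we get
$$\ell^j|Q_j|_i\lesssim\alpha\sum_{j'<j}\ell^{j'}|D^{j'}z|_i\qquad(1\le i\le s-j+1).\tag{5.8}$$
Applying $\mathcal JD^j$ to (5.6) gives
$$\partial_tD^jz+\Pi\mathcal M\partial_x\mathcal JB\mathcal J^*\big[G_jD^jz+Q_j\big]=-\Pi\mathcal JD^j\mathcal P(u^{[N]}).\tag{5.9}$$

*Step 2: Recovering $\mathcal N$ from $\mathcal N_0$.* We claim that
$$\mathcal N\lesssim\mathcal N_0+C_N\alpha^2\mu^N.\tag{5.10}$$
In the lattice case $\mathcal N\sim\mathcal N_0$. In the PDE case, let $j<s$ and apply Lemma 5.2 with $g=D^jw$ and $i=s-j-1$. By (5.9) and (5.4),
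$$\begin{aligned}\ell^j|D^jz|_{s-j}\lesssim{}&\ell^{j+1}|D^{j+1}z|_{s-j-1}+\ell^j|Q_j|_{s-j}\\&+\ell^j\big|(G_j-h''(p))D^jz\big|_{s-j}+\mathcal N_0+C_N\alpha^2\mu^N.\end{aligned}$$
By (5.8) and (5.3), the second term on the right is at most $\theta\mathcal N+C_\theta\mathcal N_0$. By (5.2) and (5.7), the third is $\lesssim\delta\mathcal N$. Use these inequalities in turn for $j=s-1,\dots,0$, and take $\theta$ small. This proves (5.10).

*Step 3: The energy estimate.* Define
$$E^2=\sum_{j=0}^s\ell^{2j-1}\langle G_jD^jz,D^jz\rangle.$$
We have $D^jz=\mathcal JD^jw$ and $\|G_j-h''(p)\|_\infty\lesssim\delta$. So (5.5) gives $E\sim\mathcal N_0$.

Differentiate $E^2$ using (5.9). The matrices $G_j$ are symmetric, and the operator $\Pi\mathcal M\partial_x\mathcal JB\mathcal J^*$ is skew-adjoint. So the principal term vanishes:
$$\big\langle G_jD^jz,\ \Pi\mathcal M\partial_x\mathcal JB\mathcal J^*\,G_jD^jz\big\rangle=0.$$
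For the other terms we have $|\ell'/\ell|\lesssim1/\tau$ and
$$\|\partial_tG_j\|_\infty\lesssim\|p_t\|_\infty+|z_t|_1\lesssim1/\tau.$$
The bound on $z_t$ comes from (5.7), combined with (5.6) in the lattice case. Also, by (5.4) and (5.8),
$$\ell^j\big|\mathcal M\partial_x\mathcal JB\mathcal J^*Q_j\big|_0\lesssim\ell^{j-1}|Q_j|_1\lesssim\mathcal N/\tau.$$
Using (5.10), we conclude that
$$E'\le\frac{C_*}\tau E+C_N\frac{\alpha^2\mu^N}\tau,$$
where $C_*$ does not depend on $N$.

Choose $N$ so that the exponent $\beta$ in (4.9) exceeds $C_*$. Since $\tau'=-1$,
$$(\tau^{C_*}E)'\le C_N\delta^{N(2q+3)}\tau^{C_*-\beta-1}.$$
Integrating and using the initial bound, we get $E\le C_N\alpha^2\mu^N$. By (5.10),
$$\mathcal N\le C_N\alpha^2\mu^N\le C_N\delta^2.$$
For small $\epsilon$ this improves on (5.7). So the solution of (5.6) exists, and obeys this bound, on all of $I$.

*Step 4: Removing $\Pi$.* Fix $\epsilon$ and let $\Pi$ increase to the identity. The functions $w$ are bounded in $L^\infty(I;H^s)$ and uniformly Lipschitz with values in $L^2$. By the Arzelà–Ascoli theorem, a subsequence converges in $C(I;H^{s-1}_{\rm loc})$. For large $s$ the limit solves (5.6) without $\Pi$, and it obeys the stated bound. ∎

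### 5.3. Proof of Theorem 1.2

Apply Proposition 5.1 with $s+1$ in place of $s$. By interpolation, $u^\epsilon-u^{[N]}$ is continuous with values in $H^s$. By Propositions 4.1(i) and 4.2, $u^\epsilon$ then lies in the stated class. Sobolev's inequality, Proposition 4.2 and (3.3) give
$$\sum_{i\le s}\ell^i\big\|\partial_x^i(u^\epsilon-u^{[1]})\big\|_\infty\lesssim\alpha^2\mu\le\delta^2.$$
For $|T|\le M$ we have $\ell\sim\delta^{q+1}$. So (i) and (ii) follow from Proposition 4.1(iii).

If $u^\epsilon+w$ is a second solution in the same class, then
$$w_t+\mathcal M\partial_xB\mathcal J^*G\mathcal Jw=0,\qquad G=\int_0^1h''(\mathcal Ju^\epsilon+\theta\mathcal Jw)\,d\theta.$$
While $w$ is small, $\langle G\mathcal Jw,\mathcal Jw\rangle$ is comparable to $\|\mathcal Jw\|_2^2$. Its time derivative is $\langle G_t\mathcal Jw,\mathcal Jw\rangle$, and $G_t$ is bounded because $s$ is large. Gronwall's inequality and continuity give $w=0$. ∎

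## 6. The model problem

We now prove Proposition 1.1. Pole-free solutions were constructed in [CV, C] from Riemann–Hilbert problems. We need the uniform bounds (1.4), so we construct $U$ directly as a solution of KdV. Solutions of KdV that grow at infinity were studied by Menikoff [Me].

### 6.1. An algebraic identity

We use two classical facts about the Lenard polynomials (see [L]).

- $\mathcal L_j[U]-U^j/j!$ is a sum of monomials having $j-i$ factors and $2i$ derivatives in total, with $i\ge1$.
- $\mathcal L_j$ is the variational derivative of a functional conserved by KdV.

Since $\mathcal L_2=\frac12U^2+\frac1{12}U_{XX}$, the second fact says that the linearization $\mathcal L_j'$ is symmetric and that $\int\mathcal L_j\,\partial_X\mathcal L_2\,dX=0$ for $U\in C_c^\infty$. Varying $U$ in this integral gives $\mathcal L_j'\,\partial_X\mathcal L_2=\mathcal L_2'\,\partial_X\mathcal L_j$. This identity is local, so it holds for every smooth $U$. With
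$$\mathsf F[U]=U_T+\partial_X\mathcal L_2[U],\qquad\mathsf S[U]=X-TU+\mathcal L_{q+1}[U],$$
it implies
$$\big(\partial_T+U\partial_X+\tfrac1{12}\partial_X^3\big)\mathsf S[U]=\big(\mathcal L_{q+1}'[U]-T\big)\mathsf F[U].\tag{6.1}$$

### 6.2. The formal solution

Say that a smooth function on $\mathcal C$ has degree $\nu$ if it is multiplied by $\eta^\nu$ under $(X,T)\mapsto(\eta^{q+1}X,\eta^qT)$, $\eta>0$. We seek a formal solution $\sum_{j\ge0}U_j$ of $\mathsf S=0$, with $U_j$ of degree $1-j(2q+3)$.

The part of $\mathsf S$ of top degree vanishes by the definition of $U_0$. For $j\ge1$, the part of degree $q+1-j(2q+3)$ equals $(U_0^q/q!-T)U_j$ plus a differential polynomial in $U_0,\dots,U_{j-1}$. This determines $U_j$.

The series also solves $\mathsf F=0$. Indeed, by (6.1), a nonzero part of $\mathsf F$ of highest degree would vanish after multiplication by the positive function $U_0^q/q!-T$.

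Multiply the $U_j$ by a cutoff of degree zero that is supported in $\mathcal C$ and equals $1$ on the same region with $\theta_0/2$ in place of $\theta_0$. Cut each term off near the origin and sum as in Borel's lemma. We obtain a real $U^*\in C^\infty(\mathbb R^2)$ that satisfies (1.4). On each half plane $T\le M$, the functions $\mathsf F[U^*]$ and $\mathsf S[U^*]$ are rapidly decreasing together with all their derivatives.

### 6.3. The exact solution

We seek $U=U^*+Z$ with $Z$ rapidly decreasing. Let $\eta\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. For large $L$ put $b=\eta(X/L^2)U^*$. Uniformly in $L$, on $-L\le T\le M$,
$$\|\partial_X^ib\|_\infty\lesssim\langle T\rangle^{-1}\quad(i\ge1),\qquad|b|\lesssim\langle T\rangle^{-1}|X|+\langle T\rangle.\tag{6.2}$$
Consider
$$Z_T+(bZ)_X+ZZ_X+\tfrac1{12}Z_{XXX}=-\mathsf F[U^*],\qquad Z(\cdot,-L)=0.\tag{6.3}$$
This is the KdV equation for $b+Z$, with Schwartz datum and Schwartz forcing. The energy method [BS, K] gives a local Schwartz solution, which continues as long as its $H^2$ norm is bounded. For $s\ge2$ it satisfies
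$$\frac d{dT}\|Z\|_{H^s}\le C_s\big(\langle T\rangle^{-1}+\|Z_X\|_\infty\big)\|Z\|_{H^s}+\|\mathsf F[U^*]\|_{H^s}.\tag{6.4}$$
For $s=0$ the same holds without the term $\|Z_X\|_\infty$. We derive bounds that are uniform in $L$.

*Large negative times.* As long as $T\le0$ and $\|Z\|_{H^2}\le\langle T\rangle^{-1}$, (6.4) gives
$$\|Z(T)\|_{H^s}\le\int_{-\infty}^T\Big(\frac{\langle T'\rangle}{\langle T\rangle}\Big)^{C_s'}\big\|\mathsf F[U^*](T')\big\|_{H^s}\,dT'\lesssim\langle T\rangle^{-N}$$
for all $s$ and $N$. By continuity these bounds hold for $T\le-T_0$, with $T_0$ independent of $L$.

*Bounded times.* On $[-T_0,M]$ the case $s=0$ of (6.4) bounds $\|Z\|_2$. Hence $\|Z\|_\infty\lesssim\|Z\|_{H^2}^{1/4}$ and $\|Z_X\|_2^2\lesssim\|Z\|_{H^2}$. Consider the KdV invariant
$$\mathcal I=\int\Big(\tfrac1{480}Z_{XX}^2-\tfrac1{24}ZZ_X^2+\tfrac1{24}Z^4\Big)dX.$$
The preceding bounds give $1+\|Z\|_{H^2}^2\sim C+\mathcal I$ for a suitable $C$.

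Only $(bZ)_X$ and the forcing contribute to $d\mathcal I/dT$. The terms in which $b$ is not differentiated add up to $-b$ times the $X$-derivative of the density of $\mathcal I$. After one integration by parts, only derivatives of $b$ remain. So (6.2) gives $|d\mathcal I/dT|\lesssim C+\mathcal I$. This bounds $\|Z\|_{H^2}$, and then (6.4) bounds every $\|Z\|_{H^s}$.

*Decay in $X$.* Multiply (6.3) by $X^m$, and treat $X^mZZ_X$ as $Z_X\cdot X^mZ$. By (6.2) and the bounds just proved,
$$\frac d{dT}\|X^mZ\|_{H^s}\le\frac C{\langle T\rangle}\|X^mZ\|_{H^s}+C\langle T\rangle\sum_{m'<m}\|X^{m'}Z\|_{H^{s+2}}+\|X^m\mathsf F[U^*]\|_{H^s}.$$
By induction on $m$, we get $\|X^mZ\|_{H^s}\lesssim\langle T\rangle^{-N}$ on $T\le M$, for all $m,s,N$. Time derivatives are controlled by the equation.

Let $L\to\infty$ along a subsequence that converges for every $M$. We obtain a real smooth solution $U=U^*+Z$ of KdV on $\mathbb R^2$, with $Z$ and its derivatives rapidly decreasing on each half plane $T\le M$. In particular (1.4) holds.

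### 6.4. The Painlevé equation and uniqueness

The function $\mathsf S=\mathsf S[U]$ is rapidly decreasing on $T\le M$. By (6.1),
$$\frac d{dT}\|\mathsf S\|_2^2=\int U_X\mathsf S^2\,dX\le C\langle T\rangle^{-1}\|\mathsf S\|_2^2.$$
Integrating from $T=-\infty$ gives $\mathsf S=0$.

Finally, let $\tilde U$ be another solution of KdV satisfying (1.4), and put $Y=U-\tilde U$. For $T<0$ we have $-\partial_XU_0=(U_0^q/q!-T)^{-1}\le|T|^{-1}$. So for large negative $T$,
$$\frac d{dT}\|Y\|_2^2=-\frac12\int(U+\tilde U)_XY^2\,dX\le\frac2{|T|}\|Y\|_2^2.$$
Thus $|T|\,\|Y\|_2$ is nonincreasing there. It tends to $0$ as $T\to-\infty$, since (1.4) gives $\|Y\|_2\lesssim|T|^{-3/2}$. Hence $Y=0$ for large negative $T$, and then for all $T$ by Gronwall's inequality. This proves Proposition 1.1. ∎
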